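\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{algo}[theorem]{Algorithm}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\err}{err}

\title[Optimal adaptive methods for obstacle and contact problems]{An adaptive finite element method of optimal complexity for obstacle and contact problems based on multilevel frames}
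\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an adaptive finite element method of arbitrary fixed degree for the obstacle problem and for Signorini's contact problem in dimension $d\ge2$. It converges linearly and attains the rate $s$ of unconstrained best approximation in $H^1$, up to data oscillation, in terms of both the number of elements and the total number of operations. For the obstacle problem this holds for all $s<3/(2d-2)$, and no sequence of bisection meshes exceeds this threshold in the presence of a curved nondegenerate free boundary. For Signorini's problem it holds for all $s$ if $d=2$, and for $s<1/(d-2)$ otherwise. The proof extends residual estimation by finite element frames to variational inequalities.
\end{abstract}

\maketitle

\section{Introduction}

Solutions of elliptic variational inequalities lose regularity along free boundaries whose position is not known in advance. They are therefore commonly approximated on adaptively refined meshes. The method analyzed here finds meshes that yield the best possible convergence rate, and its costs follow the same rate.

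\subsection{Motivation: free boundaries and optimality of solvers}
For elliptic equations, adaptive finite element methods are known to converge at optimal rates with respect to the number of elements \cite{BDD,S07,CKNS,CFPP} and with respect to computational costs \cite{GHPS}. Recent results cover all bulk parameters below one \cite{DS}, maximum marking \cite{Li}, and errors in $W^{1,p}$ \cite{Gan}.

Much less is known under unilateral constraints. There are a posteriori estimates for obstacle and contact problems \cite{Vee,KVW} and convergence proofs for obstacle problems \cite{BCH,SV}. The only optimality theorem for these problems that we are aware of is due to Carstensen and Hu \cite{CH}. It treats piecewise linear elements and an affine obstacle, and it counts elements. To our knowledge, optimal rates have remained open for Signorini's problem with elements of any degree, and for the obstacle problem with elements of degree two or higher. In the latter case the free boundary itself calls for local refinement.

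There are two obstructions. First, the residual of the exact solution is the contact force, so that the size of a residual does not measure the error. Second, C\'ea's lemma is not available, and interpolation that preserves positivity has limited accuracy \cite{NW}. It is thus not clear whether discrete solutions reach the rate of best approximation on \emph{any} sequence of meshes.

\subsection{Problem statement}
Let $D\subset\R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain with a conforming triangulation $\cT_0$, and let $\Gamma_D$ be a nonempty union of boundary facets. We write $\norm{\cdot}$ for the norm of $V=H^1(D)^r$, $V_0$ for the subspace with zero trace on $\Gamma_D$, and $v^i$ for the components of $v\in V$. For square integrable $f$ and $f_N$, we seek the minimizer $u$ of
\[
 E(v)=\frac12a(v,v)-\int_D f\cdot v-\int_{\partial D\setminus\Gamma_D}f_N\cdot v
 \quad\text{over}\quad
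 \cK=\{v\in u_0+V_0\colon v^1\ge0\text{ on }\Sigma\}
\]
in the following two cases.
\begin{enumerate}
\item[(O)] \emph{Obstacle problem:} $r=1$, $a(v,w)=\int_D\nabla v\cdot\nabla w$, $\Gamma_D=\partial D$, and $\Sigma=\overline D$.
\item[(S)] \emph{Signorini problem:} $a$ is the form in (O) or, with $r=d$, that of linear elasticity with constant Lam\'e coefficients. The set $\Sigma$ is a union of boundary facets not contained in $\Gamma_D$, and it is the closure of a Lipschitz domain in a hyperplane.
\end{enumerate}
We put $k=\dim\Sigma$ and denote by $\partial\Sigma$ and $\nabla_\Sigma$ the relative boundary and the gradient on $\Sigma$. The residual of $v$ is $\sigma(v)=E'(v)$. A nonzero obstacle or gap function $\chi\in H^2(D)$ is reduced to this setting by subtracting it from $u^1$, which changes only $f$, $f_N$ and $u_0$.

\subsection{Galerkin discretization}
A \emph{mesh} is a conforming refinement of $\cT_0$ by newest vertex bisection, where $\cT_0$ satisfies the matching condition of \cite{S08}. We write $\cT'\ge\cT$ for refinements and $h_T=\abs{T}^{1/d}$. The \emph{patch} $\omega_T$ consists of the elements meeting $T$. We use the following facts \cite{BDD,S08,CKNS,GSS}.
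\begin{enumerate}
\item[(M1)] Meshes are uniformly shape regular, and uniform refinements of $\cT_0$ are conforming. The overlay of two meshes is a mesh with $\#(\cT\vee\cT')\le\#\cT+\#\cT'-\#\cT_0$.
\item[(M2)] If $\cT_{n+1}$ is the coarsest mesh refining $\cT_n$ in which the elements of $\cM_n\subseteq\cT_n$ are bisected, then $\#\cT_n-\#\cT_0\lesssim\sum_{i<n}\#\cM_i$. In particular, every partition obtained by bisection is refined by a mesh of comparable cardinality.
\item[(M3)] In each such step, generations increase by at most a constant $n_0$.
\end{enumerate}

Fix $p\ge1$ and let $V(\cT)\subset V$ consist of the piecewise polynomials of degree $p$. We expand $v=\sum_\alpha v_\alpha\varphi_\alpha$ in the continuous Bernstein basis, whose functions $\varphi_\alpha\ge0$ are associated with the Lagrange nodes $x_\alpha$. Bernstein coefficients always refer to degree $p$. Those of an affine function are its values at the $x_\alpha$, and subdivision replaces coefficients by convex combinations. As in \cite{KS}, we impose the constraint on the coefficients:
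\[
 \cK(\cT)=\{v\in V(\cT)\cap(u_0+V_0)\colon v_\alpha^1\ge0\text{ if }x_\alpha\in\Sigma\}.
\]
Then $\cK(\cT)\subseteq\cK(\cT')\subset\cK$ for $\cT'\ge\cT$. \emph{We assume throughout that $u_0\in\cK(\cT_0)$.} The minimizer $u_\cT$ of $E$ over $\cK(\cT)$ satisfies
\begin{equation}\label{eq:convex}
 \norm{v-u_\cT}^2\lesssim E(v)-E(u_\cT),\qquad v\in\cK(\cT),
\end{equation}
and the same holds for $u$ and $\cK$. Hidden constants may depend on the initial geometry, on $a$, $p$, $s$ and on the parameters of the method, but not on meshes, data or contact sets.

\subsection{Approximability}
With $\Pi$ the $L_2$-projection onto polynomials of degree $p$ on an element or facet, let
\[
 \osc_T^2=h_T^2\norm{f-\Pi f}_{L_2(T)}^2+h_T\norm{f_N-\Pi f_N}^2_{L_2(\partial T\cap\partial D\setminus\Gamma_D)} .
\]
Our benchmark is the one used for linear equations,
\[
 \err(\cT)=\min_{v\in V(\cT)}\norm{u-v}+\Bigl(\sum_{T\in\cT}\osc_T^2\Bigr)^{1/2}.
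\]
It involves neither the constraint nor the contact force, and it does not increase under refinement. For $s>0$ we set
\[
 A_s=\sup_{N\ge\#\cT_0}N^s\min_{\#\cT\le N}\err(\cT)+\norm{u_0}+\norm{f}_{L_2}+\norm{f_N}_{L_2}.
\]

\subsection{Adaptive scheme and novel contributions}
Our main result, Theorem~\ref{thm:main}, states that accuracy $\varepsilon$ is reached with $O((A_s/\varepsilon)^{1/s})$ elements and operations for every
\begin{equation}\label{eq:sstar}
 s<s^*=\begin{cases}3/(2d-2)&\text{in case (O)},\\ 1/(d-2)&\text{in case (S)},\end{cases}
\end{equation}
where $1/0=\infty$. The method does not use $s$. In both cases, this range contains the full rate $p/d$ for $p=1$ in every dimension and for $p=2$ in dimensions two and three. For planar contact problems it contains all rates. For obstacle problems with a curved nondegenerate free boundary, no rate above $s^*$ is possible with any degree (Proposition~\ref{prop:sharp}).

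The approach comes from the work of Bachmayr, Eigel, Eisenmann and Voulis \cite{BEEV} on stochastic Galerkin methods for linear problems; see also \cite{HS,BEV}. They measure residuals by their coefficients in the frame of hat functions on all levels, which requires no Galerkin orthogonality. For piecewise polynomial residuals, they show that the contributions far below the mesh scale decay geometrically relative to the total. The more slowly decaying contributions of edges can be followed to greater depth, because edges meet few frame elements \cite[Lem.~2.4, 3.4]{BEEV}.

We extend both parts of this idea. On the scales resolved by the mesh, we replace each frame coefficient by a convex function of one variable. This yields a two-sided bound for the algebraic error of any admissible function, together with a correction (Theorem~\ref{thm:frame}). For the finer scales we introduce new local indicators. The terms that the constraint adds to them are not bounded by the error. However, they concentrate near element boundaries and zeros of polynomials, and hence obey a relative tail estimate of the above kind (Lemma~\ref{lem:tail}). This estimate shows that they do not affect any rate below $s^*$.

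Several further ingredients have precedents. Discarding residuals of the correct sign in the contact zone goes back to \cite{Vee,FV}. Chen, Peng and Wang \cite{CPW} use Moreau envelopes to eliminate vertices of trees, and compress them up to a dilation, in a randomized solver for obstacle problems on graphs. Its cost carries a factor $\log^8N$, and the global bounds for the multigrid methods in \cite{Tai,GK} depend on the number of levels, so these results do not suffice for our purposes. Lemma~\ref{lem:cea} uses a posteriori techniques for an a priori bound, in the spirit of \cite{Gudi}. The final counting argument follows \cite{S07,CKNS,GHPS}.

\subsection{Outline}
Section~\ref{sec:frames} contains the frame estimate under constraints. Section~\ref{sec:solver} describes the indicators and the adaptive solver. Convergence and optimality are proved in Section~\ref{sec:conv}, and Section~\ref{sec:concl} lists the questions that remain.

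\section{Finite element frames}\label{sec:frames}

Fix a mesh $\cT$. Let $\cT^\ell$ arise by replacing all elements of generation greater than $\ell$ by their ancestors of generation $\ell$. This partition is conforming. Indeed, if $T,T'\in\cT^\ell$ have generations less than $\ell$ and equal to $\ell$, then each is a union of simplices of a mesh containing the other. Thus $T\cap T'$ is a convex union of faces of either simplex, and hence a common face.

Let $(\psi_\lambda)_{\lambda\in\Theta}$ consist of the distinct hat functions of $\cT^0,\cT^1,\dots$, including those at the boundary, and, with separate indices, of the $\varphi_\alpha$. We denote the node of $\psi_\lambda$ by $x_\lambda$. The level $\abs\lambda$ of a hat function is the first $\ell$ for which it occurs. A hat function of $\cT^{\ell-1}$ that is not one of $\cT^\ell$ is a combination of hat functions of level $\ell$, and a hat function of $\cT$ is a combination of the $\varphi_\alpha$. We write both relations as
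\begin{equation}\label{eq:refine}
 \psi_\mu=\sum_\lambda p_{\lambda\mu}\psi_\lambda ,
\end{equation}
where the nonzero coefficients are $p_{\lambda\mu}=\psi_\mu(x_\lambda)\ge1/\max\{2,p\}$. If $p_{\lambda\mu}>0$, we call $\mu$ a \emph{parent} of $\lambda$. The roots of this graph are the hat functions of $\cT_0$, and its leaves are the $\varphi_\alpha$. The level of a leaf is defined as one plus the largest level of its parents.

The support of a hat function of level $\ell$ contains a simplex of generation $\ell$ of $\cT^\ell$. By shape regularity, $\supp\psi_\lambda$ therefore has diameter comparable to $h_\lambda=2^{-\abs\lambda/d}$. For every $\lambda$ other than a root, and its parents $\mu$,
\begin{equation}\label{eq:graph}
 \sum_\mu p_{\lambda\mu}=1,\quad \sum_\mu p_{\lambda\mu}x_\mu=x_\lambda,\quad
 2^{1/d}h_\lambda\le h_\mu\lesssim h_\lambda,\quad \abs{x_\lambda-x_\mu}\lesssim h_\lambda .
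\end{equation}
The numbers of parents and children are bounded, and for fixed $R$ the balls $\BB(x_\lambda,Rh_\lambda)$ of one level have bounded overlap. Each new vertex creates at most three hat functions, so $\#\Theta\lesssim\#\cT$.

The following frame bound is classical; compare \cite{CNX}.

\begin{lemma}\label{lem:bessel}
We have $\norm{\sum_\lambda c_\lambda\psi_\lambda}^2\lesssim\sum_\lambda h_\lambda^{d-2}c_\lambda^2$.
\end{lemma}

\begin{proof}
The leaves have supports of bounded overlap, so it suffices to consider hat functions, scaled by $h_\lambda^{1-d/2}$. Let $\abs\mu\le\abs\lambda$ and $t=h_\lambda/h_\mu$. The inner product of the two gradients is $O(t^{d/2})$. By integration by parts, it vanishes unless $x_\lambda$ lies on a facet of $\cT^{\abs\mu}$ in $\supp\psi_\mu$. For two fixed levels, this leaves $O(t^{1-d})$ indices $\lambda$ for each $\mu$, and $O(1)$ indices $\mu$ for each $\lambda$. By Schur's test, the corresponding block of the Gram matrix has norm $O(t^{1/2})$, which is summable. The $L_2$-norms of the individual levels carry the summable factor $2^{-\ell/d}$.
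\end{proof}

The opposite frame bound is replaced by the following statement on nonnegative functions.

\begin{lemma}\label{lem:positive}
Let $z=\sum_\alpha z_\alpha\varphi_\alpha$ with scalars $z_\alpha\ge0$. Then there exist $m_\lambda,B_\lambda,\epsilon_\lambda\ge0$ such that $m_\lambda=z_\alpha$ at the leaf $\psi_\lambda=\varphi_\alpha$, $\sum_\lambda h_\lambda^{d-2}\epsilon_\lambda^2\lesssim\norm z^2$, and for all $\lambda\in\Theta$,
\[
 2m_\lambda\le B_\lambda\le3m_\lambda,\qquad
 \Bigl|m_\lambda-\sum_\mu p_{\lambda\mu}m_\mu\Bigr|\le\epsilon_\lambda,\qquad
 B_\mu\le B_\lambda+\epsilon_\lambda\ \text{ for all parents $\mu$ of $\lambda$}.
\]
\end{lemma}

\begin{proof}
Taking the modulus of an extension, we may assume $0\le z\in H^1(\R^d)$. By \eqref{eq:graph}, we can fix $R$ such that $\BB(x_\lambda,Rh_\lambda)$ contains $\supp\psi_\lambda$ and lies in the corresponding ball of each parent. Let $\pi_\lambda$ be the best affine approximation of $z$ in $L_2(\BB(x_\lambda,5Rh_\lambda))$, and denote its error by $h_\lambda^{d/2}\delta_\lambda$. Splitting $z$ at frequency $2^{\ell/d}$ and applying Poincar\'e's inequality to the low frequencies gives
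\[
 \sum_{\abs\lambda=\ell}h_\lambda^{d}\delta_\lambda^2\lesssim\int_{\R^d}\min\{1,2^{-4\ell/d}\abs\xi^4\}\abs{\hat z(\xi)}^2\,d\xi .
\]
Multiplying by $2^{2\ell/d}$ and summing, we obtain $\sum_\lambda h_\lambda^{d-2}\delta_\lambda^2\lesssim\norm z^2$, a case of Dorronsoro's estimate \cite{Dor}. If $\mu$ is a parent of $\lambda$, then $\delta_\lambda\lesssim\delta_\mu$, and $\abs{\pi_\lambda-\pi_\mu}\lesssim\delta_\mu$ on $\BB(x_\mu,5Rh_\mu)$.

Let $n_\lambda=\pi_\lambda(x_\lambda)-Rh_\lambda\abs{\nabla\pi_\lambda}$ be the minimum of $\pi_\lambda$ on $\BB(x_\lambda,Rh_\lambda)$. Since these balls are nested, $n_\mu\le n_\lambda+C\delta_\mu$. At leaves, set $m_\lambda=z_\alpha$ and $B_\lambda=3m_\lambda$. Elsewhere, set $m_\lambda=\pi_\lambda(x_\lambda)$, which is a mean value of $z$, and $B_\lambda=\max\{2m_\lambda,3n_\lambda\}$. At leaves, equivalence of norms on one element gives $\abs{m_\lambda-\pi_\lambda(x_\lambda)}\lesssim\delta_\lambda$. Thus $B_\lambda\ge3n_\lambda-C\delta_\lambda$ in all cases. If $\lambda$ is not a root, \eqref{eq:graph} applied to $\pi_\lambda$ shows that $\abs{m_\lambda-\sum_\mu p_{\lambda\mu}m_\mu}\lesssim\sum_\mu\delta_\mu$, with the sum taken over the parents.

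If $B_\mu=3n_\mu$, we already have $B_\mu\le B_\lambda+C\delta_\mu$. Otherwise $m_\mu<3Rh_\mu\abs{\nabla\pi_\mu}$, so that $\pi_\mu\le-m_\mu/3$ on a fixed fraction of $\BB(x_\mu,5Rh_\mu)$. As $z\ge0$, this forces $B_\mu=2m_\mu\lesssim\delta_\mu$. We can therefore take $\epsilon_\lambda=C\sum_\mu\delta_\mu$, and $\epsilon_\lambda=m_\lambda\lesssim\norm z$ at the roots.
\end{proof}

From now on, $\Theta$ consists of $r$ disjoint copies of the above graph, one for each unit vector $\be_i\in\R^r$. By Lemma~\ref{lem:bessel}, we can fix $\kappa$ such that with $\kappa_\lambda=\kappa h_\lambda^{d-2}$,
\begin{equation}\label{eq:kappa}
 a(w,w)\le\sum_\lambda\kappa_\lambda c_\lambda^2\quad\text{for } w=\sum_\lambda c_\lambda\psi_\lambda .
\end{equation}
The \emph{height} $j_\lambda$ is the length of the longest path from $\lambda$ to a leaf, and we set $\gamma_\lambda=1+(j_\lambda+1)^{-2}$.

Let $v\in\cK(\cT)$. At a leaf, define $G_\lambda(t)=t\langle\sigma(v),\psi_\lambda\rangle$ if $v+t\psi_\lambda\in\cK(\cT)$, and $G_\lambda(t)=\infty$ otherwise. Proceeding towards the roots, let
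\begin{equation}\label{eq:up}
 M_\lambda(t)=\min_{y\in\R}\Bigl\{G_\lambda(y)+\frac{\kappa_\lambda}2(y-t)^2\Bigr\},\qquad
 G_\mu=\sum_\lambda p_{\lambda\mu}\tilde M_\lambda ,
\end{equation}
where $\tilde M_\lambda$ is any convex function with
\begin{equation}\label{eq:dilate}
 M_\lambda(t)\le\tilde M_\lambda(t)\le M_\lambda(0)+\gamma_\lambda^{-2}\bigl(M_\lambda(\gamma_\lambda^2t)-M_\lambda(0)\bigr),\qquad t\in\R.
\end{equation}
This freedom is used in Section~\ref{sec:cost} to control the costs. All these functions are nonpositive at zero. Returning from the roots, put $t_\lambda=\sum_\mu p_{\lambda\mu}y_\mu$, so that $t_\lambda=0$ at roots, and let $y_\lambda$ be the minimizer in \eqref{eq:up} for $t=t_\lambda$. We define
\begin{equation}\label{eq:rho}
 \rho(v)^2=-\sum_{\lambda\text{ root}}\tilde M_\lambda(0),\qquad w(v)=\sum_\lambda(y_\lambda-t_\lambda)\psi_\lambda .
\end{equation}
If all $G_\lambda$ are affine on $\R$, then $\rho(v)^2=\sum_\lambda\langle\sigma(v),\psi_\lambda\rangle^2/(2\kappa_\lambda)$, which is a frame norm of the residual as in \cite{BEEV}.

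\begin{theorem}\label{thm:frame}
For every $v\in\cK(\cT)$ we have $v+w(v)\in\cK(\cT)$ and
\[
 \rho(v)^2\le E(v)-E(v+w(v))\le E(v)-E(u_\cT)\lesssim\rho(v)^2 .
\]
\end{theorem}

\begin{proof}
By \eqref{eq:refine}, $w=w(v)=\sum_{\lambda\text{ leaf}}y_\lambda\psi_\lambda$. We have
$G_\lambda(y_\lambda)+\frac{\kappa_\lambda}2(y_\lambda-t_\lambda)^2\le\tilde M_\lambda(t_\lambda)$.
Unless $\lambda$ is a root, the right side is at most $\sum_\mu p_{\lambda\mu}\tilde M_\lambda(y_\mu)$ by convexity. When we sum over $\lambda$, the terms $G_\mu(y_\mu)$ cancel except at the leaves. Hence $v+w\in\cK(\cT)$ and
\[
 \langle\sigma(v),w\rangle+\frac12\sum_\lambda\kappa_\lambda(y_\lambda-t_\lambda)^2\le-\rho(v)^2 .
\]
With \eqref{eq:kappa}, this gives the first two inequalities.

Let $\Delta=E(v)-E(u_\cT)$ and $e=u_\cT-v$, so that $\langle\sigma(v),e\rangle\le-\Delta$ and $\norm e^2\lesssim\Delta$. Sorting the Bernstein coefficients by component and sign splits $e$ into $2r$ parts. Each has norm $\lesssim\norm e$, because neither the coefficients nor their differences increase in modulus. One part $z$ satisfies $\langle\sigma(v),z\rangle\le-\Delta/(2r)$. We work in its copy of the graph, since the other copies contribute nonnegative amounts to $\rho(v)^2$. After a reflection $t\mapsto-t$, we may assume that $z$ has nonnegative coefficients. Apply Lemma~\ref{lem:positive} to $\tau z$, where $0<\tau\le1/42$.

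For convex $G$ and $0\le m\le B$, write
\[
 G[m,B]=(1-m/B)\,G(0)+(m/B)\,G(B),\qquad G[0,0]=G(0).
\]
This is affine in $m$ and nondecreasing in $B$. It bounds the mean of $G$ under any probability measure on $[0,B]$ with barycenter $m$. By \eqref{eq:dilate}, $\tilde M_\lambda[m,B]\le M_\lambda[m,\gamma_\lambda^2B]$. Let $\Gamma_\lambda$ be the largest product of the $\gamma_\mu^2$ along a path from a root to $\lambda$. Heights decrease strictly along paths, so $\Gamma_\lambda\le\prod_{n\ge1}(1+n^{-2})^2<14$. Put $B'_\lambda=\Gamma_\lambda B_\lambda\le42m_\lambda$ and $Q_\lambda=G_\lambda[m_\lambda,B'_\lambda]$. At a leaf, $G_\lambda$ is linear on $[0,B'_\lambda]\subseteq[0,z_\alpha]$, and therefore $\sum_{\lambda\text{ leaf}}Q_\lambda=\tau\langle\sigma(v),z\rangle$.

If $\lambda$ is not a root, let $\bar m=\sum_\mu p_{\lambda\mu}m_\mu$ and $\bar B=B'_\lambda+14\epsilon_\lambda$. We claim that
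\begin{equation}\label{eq:step}
 \sum_\mu p_{\lambda\mu}\tilde M_\lambda[m_\mu,B'_\mu]\le M_\lambda[\bar m,\bar B]\le Q_\lambda+C\kappa_\lambda\epsilon_\lambda^2 .
\end{equation}
The first inequality holds because $\gamma_\lambda^2B'_\mu\le\bar B$ for all parents. The second is clear if $\bar B=0$. Otherwise, let $\nu=\bar m/\bar B\le\frac12$. If $\nu B'_\lambda\le m_\lambda$, set $\xi_0=(m_\lambda-\nu B'_\lambda)/(1-\nu)$ and $\xi_1=B'_\lambda$. If not, then $\nu>1/42$, and we set $\xi_0=0$ and $\xi_1=m_\lambda/\nu$. In both cases,
\[
 \xi_0,\xi_1\in[0,B'_\lambda],\qquad(1-\nu)\xi_0+\nu\xi_1=m_\lambda,\qquad \xi_0\le16\epsilon_\lambda,\qquad\abs{\xi_1-\bar B}\le42\epsilon_\lambda .
\]
Using $\xi_0$ and $\xi_1$ as competitors for $M_\lambda(0)$ and $M_\lambda(\bar B)$ proves \eqref{eq:step}.

At a root, $\tilde M_\lambda(0)\le G_\lambda(m_\lambda)+\kappa_\lambda m_\lambda^2/2\le Q_\lambda+\kappa_\lambda\epsilon_\lambda^2/2$. We add these inequalities to \eqref{eq:step}, summed over $\lambda$. The $Q_\mu$ cancel except at the leaves, and so
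\[
 -\rho(v)^2\le\tau\langle\sigma(v),z\rangle+C\tau^2\norm z^2\le\bigl(-\tau/(2r)+C'\tau^2\bigr)\Delta .
\]
A sufficiently small fixed $\tau$ yields $\Delta\lesssim\rho(v)^2$.
\end{proof}

\section{Adaptive solver}\label{sec:solver}

Each step of the solver compares $\rho(v)$ with an estimate $\eta(v)$ for the scales below the mesh. Depending on the outcome, it either adds the correction $w(v)$ or refines the mesh. We first construct $\eta$, then study its decay under refinement by several levels, and finally turn to the costs of $\rho$ and $w$.

\subsection{Residual estimation}
Integration by parts gives, for $v\in V(\cT)$ and $w\in V_0$,
\[
 \langle\sigma(v),w\rangle=\sum_S\int_S\sigma_S(v)\cdot w ,
\]
where $S$ runs over the elements and the facets not contained in $\Gamma_D$. The $\sigma_S(v)$ are the usual element residuals, flux jumps and boundary residuals. For $S\subseteq T$ of codimension $c\in\{0,1\}$, put
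\[
 \abs\xi_S=h_T^{1-c/2}\norm\xi_{L_2(S)},\qquad \abs w_{S,*}=h_T^{c/2-1}\norm w_{L_2(S)} .
\]
By the trace inequality, $\abs w_{S,*}\lesssim\norm w_T:=h_T^{-1}\norm w_{L_2(T)}+\norm{\nabla w}_{L_2(T)}$. In the linear case, the sum of the $\abs{\sigma_S}_S^2$ bounds the frame coefficients below the mesh scale; see the proof of \cite[Lem.~2.4]{BEEV}. We modify this expression on the \emph{cells}, by which we mean those $S\subseteq\Sigma$ that have dimension $k$. Each cell belongs to exactly one element $T$.

On a cell $S$, let $P_S$ be the cone of polynomials in $\PP_p(S)$ whose Bernstein coefficients lie in $[c,2c]$ for some $c\ge0$. Set $C_S=P_S\,\be_1$ for cells that do not meet $\Gamma_D$, and $C_S=\{0\}$ for all other elements and facets.

Next, let $q$ be a scalar or vector-valued function that is a polynomial of degree at most $p$ on each cell and zero outside $\Sigma$. Let $U_S(q)$ be the largest modulus of a Bernstein coefficient of the derivatives $\partial_jq^i$ on $S$, in fixed Cartesian coordinates on $\Sigma$. Let $L_S(q)$ be the maximum over $i$ of the distance from zero to the convex hull of the Bernstein coefficients of $q^i$. With a parameter $\Lambda\ge1$ and with $[q]$ denoting jumps, define
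\[
 Y_S(q)=\abs S^{1/2}\bigl(\Lambda h_TU_S(q)-L_S(q)\bigr)_+,\qquad X_S(q)=h_T^{1/2}\norm{[q]}_{L_2(\partial S)} .
\]
Thus $Y_S(q)$ vanishes if $q$ is nearly constant on $S$ relative to its size. We use two weighted versions, for gradients and for forces:
\[
 Z_S(q)^2=h_T^{d-k}\bigl(Y_S(q)^2+(d-k)X_S(q)^2\bigr),\qquad
 \tilde Z_S(q)^2=h_T^{2-(d-k)}\bigl(Y_S(q)^2+X_S(q)^2\bigr).
\]
Note that $Z_S$ has no jump term in case (O). The quantity $\tilde Z_S$ occurs only in the analysis. The indicators are
\begin{equation}\label{eq:eta}
 \eta_T(v)^2=\sum_{S\subseteq T}\min_{c\in C_S}\abs{\sigma_S(v)-c}_S^2+\sum_{\text{cells }S\subseteq T}Z_S(\nabla_\Sigma v^1)^2 ,
\end{equation}
and $\eta(\cR,v)^2=\sum_{T\in\cR}\eta_T(v)^2$. The minima are quadratic programs of fixed size. As usual, we assume that the required local integrals of the data cost $O(1)$ operations each. Then the same holds for $\eta_T(v)$.

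\begin{lemma}\label{lem:stab}
Let $v,\tilde v\in V(\cT)$ and $\cR\subseteq\cT$. Then $\abs{\eta(\cR,v)-\eta(\cR,\tilde v)}\lesssim\norm{v-\tilde v}$. For $\cT'\ge\cT$, the indicators of $v$ on $\cT\cap\cT'$ are the same for both meshes, and
\[
 \eta(\cT'\setminus\cT,v)^2\le2^{-1/d}\,\eta(\cT\setminus\cT',v)^2 .
\]
\end{lemma}

\begin{proof}
Distances to sets are Lipschitz continuous. By inverse estimates, so are $Y_S$ and $X_S$ with respect to the $L_2$-norm on $S$ and its neighbors. Further inverse estimates give the first claim. For cells $S'\subseteq S$ of elements $T'\subseteq T$, subdivision shows that restrictions of $C_S$ lie in $C_{S'}$, that $U_{S'}\le U_S$, and that $L_{S'}\ge L_S$. Hence
\begin{equation}\label{eq:Ymono}
 \abs{S'}^{-1/2}Y_{S'}(q)\le(h_{T'}/h_T)\,\abs S^{-1/2}Y_S(q).
\end{equation}
No jumps occur inside old elements or cells. Every term in \eqref{eq:eta} therefore gains at least the factor $h_{T'}/h_T\le2^{-1/d}$.
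\end{proof}

\begin{lemma}\label{lem:star}
There exists $\Lambda_0$ such that the following hold for $\Lambda\ge\Lambda_0$.
\begin{enumerate}[{\rm(a)}]
\item For scalar $q$ and a cell $S$, we have $\norm q_{L_2(S)}\lesssim Y_S(q)$ or $q|_S\in P_S\cup(-P_S)$.
\item If the cells $S,S'$ contain the point $x$, then
\[
 \norm q_{L_2(S)}\lesssim\norm q_{L_2(S')}+\sum_{\text{cells }S''\ni x}\bigl(Y_{S''}(q)+X_{S''}(q)\bigr).
\]
If $x\in\partial\Sigma$, the first term on the right can be omitted.
\item If $v\in V(\cT)$, $x_\alpha\in\Sigma\setminus\Gamma_D$ and $v^1_\alpha\le0$, then
\[
 \sum_{\text{cells }S\ni x_\alpha}\abs{v^1}_{S,*}\lesssim\sum_{T\ni x_\alpha}\eta_T(v)+\sum_{\text{cells }S\ni x_\alpha}\abs{\min\{v^1,0\}}_{S,*}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, constants do not depend on $\Lambda$. The values and the Bernstein coefficients of $q$ on $S$ vary by at most a multiple of
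\begin{equation}\label{eq:var}
 h_TU_S\le\Lambda^{-1}\bigl(\abs S^{-1/2}Y_S+L_S\bigr),\qquad\text{where }L_S\le\min_S\abs q .
\end{equation}
If $L_S\le\abs S^{-1/2}Y_S$, we obtain the first alternative in (a). Otherwise the coefficients have one sign, their smallest modulus is $L_S$, and they vary by at most $CL_S/\Lambda\le L_S$.

Since $\Sigma$ is Lipschitz, the cells containing $x$ are connected through common $(k-1)$-faces. Their number is bounded and they have comparable size $h$. Let $g$ be the supremum of $\abs q$ on their union, and let $\epsilon$ be $h^{-k/2}$ times the sum in (b). By \eqref{eq:var}, $q$ varies by at most $C(g/\Lambda+\epsilon)$ on this union, and only jumps between these cells enter this bound. If $x\in\partial\Sigma$, one of the cells has a $(k-1)$-face in $\partial\Sigma$, on which $\abs q\lesssim\epsilon$. For large $\Lambda$, this proves (b).

For (c), take $x=x_\alpha$ and $q=\nabla_\Sigma v^1$. In case (O), $x_\alpha$ is an interior point, and we keep only the jumps between cells in $\epsilon$. These equal the flux jumps in modulus. In both cases, therefore, $h^{d/2}\epsilon\lesssim\sum_{T\ni x_\alpha}\eta_T(v)$. Let $n$ be the root mean square of $\min\{v^1,0\}$ on the union of the cells. If $x_\alpha\in\partial\Sigma$, then $g\lesssim\epsilon$ by (b). Otherwise the union contains a $k$-dimensional ball of radius $ch$ about $x_\alpha$. Choose a value $\xi$ of $q$ with $\abs\xi=g$. Since $\abs{v^1(x_\alpha)-v_\alpha^1}\lesssim h^2U_S(q)$ and $v^1_\alpha\le0$, on this ball we have
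\[
 v^1(x')\le\xi\cdot(x'-x_\alpha)+Ch(g/\Lambda+\epsilon).
\]
The first term is at most $-chg/2$ on a fixed fraction of the ball. For large $\Lambda$, it follows that $hg\lesssim h\epsilon+n$. Finally, $\abs{v^1-v_\alpha^1}\lesssim hg$ on the union, and $v^1_\alpha\le0$ then gives $\abs{v^1}\lesssim hg+n$ there. Multiplication by $h^{d/2-1}$ yields (c).
\end{proof}

We fix $\Lambda\ge\Lambda_0$. Let $I$ be the Scott--Zhang projector \cite{SZ} onto $V(\cT)$, chosen to preserve discrete boundary values on $\Gamma_D$. It satisfies $\norm{w-Iw}_T\lesssim\norm{\nabla w}_{L_2(\omega_T)}$, and $Iw=w$ on $T$ if $w$ is a finite element function on $\omega_T$.

\begin{prop}\label{prop:drel}
Let $\cT'\ge\cT$, and let $\cR$ be the set $\cT\setminus\cT'$ enlarged by two layers of elements of $\cT$. Then
\[
 E(u_\cT)-E(u_{\cT'})\lesssim\eta(\cR,u_\cT)^2,\qquad E(u_\cT)-E(u)\lesssim\eta(\cT,u_\cT)^2 .
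\]
\end{prop}

\begin{proof}
Let $u'=u_{\cT'}$, or let $u'=u$ and regard all elements as refined. Put $e=u'-u_\cT$. Residuals and indicators are evaluated at $u_\cT$. Call $\alpha$ \emph{active} if $x_\alpha\in\Sigma\setminus\Gamma_D$ and $(u_\cT)^1_\alpha=0$. The discrete optimality conditions state that
\begin{equation}\label{eq:kkt}
 \langle\sigma,w\rangle=\sum_{\alpha\text{ active}}\mu_\alpha w_\alpha^1\quad\text{for }w\in V(\cT)\cap V_0,\qquad\mu_\alpha=\langle\sigma,\varphi_\alpha\be_1\rangle\ge0 .
\end{equation}

For a cell $S\ni x_\alpha$, let $\ell_{S,\alpha}(w)$ be the mean of $w^1$ on $S$ if the element of $S$ is refined. Otherwise, let it be the Bernstein coefficient of $w^1|_S$ at $x_\alpha$. Define $y\in V(\cT)$ by taking the coefficients of $Iu'$, except that
\[
 y_\alpha^1=\min_{S\ni x_\alpha}\ell_{S,\alpha}(u')\ge0\quad\text{for active }\alpha .
\]
Then $y=u'$ on each element whose patch is unrefined. For active $\alpha$,
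\[
 \ell_{S,\alpha}(u')-(Iu')^1_\alpha=\ell_{S,\alpha}(e-Ie)+\bigl(\ell_{S,\alpha}(Ie)-(Ie)^1_\alpha\bigr)+\ell_{S,\alpha}(u_\cT).
\]
The first two terms are bounded by a multiple of $h_T^{1-d/2}\norm{\nabla e}_{L_2(\omega_T)}$, where $T\supseteq S$. The third is controlled by Lemma~\ref{lem:star}(c), since $u_\cT^1\ge0$ on $\Sigma$. Hence
\begin{equation}\label{eq:y}
 \sum_T\norm{y-u'}_T^2\lesssim\norm e^2+\eta(\cR)^2 .
\end{equation}

Let $c_S\be_1\in C_S$ attain the minimum in \eqref{eq:eta}, and put $c_\alpha=\sum_S\int_Sc_S\varphi_\alpha$. Call a cell $S$ \emph{loaded} if $c_S\ne0$ and $\langle\sigma,\varphi_\alpha\be_1\rangle\ge c_\alpha/2$ for all $x_\alpha\in S$. If $c_S\neq0$ and $S\subseteq T$ is not loaded, then for some $x_\alpha\in S$,
\[
 \frac12\int_Sc_S\varphi_\alpha\le\frac{c_\alpha}2<\sum_{S'}\int_{S'}(c_{S'}-\sigma^1_{S'})\varphi_\alpha ,
\]
so that $\abs{c_S}_S\lesssim\eta(\omega_T)$. On a loaded cell, all indices are active by \eqref{eq:kkt}, and we claim that $\int_Sc_Sy^1\le2\int_Sc_S(u')^1$. If its element is unrefined, this follows from $0\le y^1\le(u')^1$ on $S$. Otherwise, $y^1$ is bounded on $S$ by the mean of $(u')^1\ge0$, and $\max_Sc_S\le2\min_Sc_S$. Consequently,
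\[
 \sum_{S\text{ loaded}}\int_Sc_S(y-u')^1\le\frac12\sum_{S\text{ loaded}}\int_Sc_Sy^1\le\sum_{\alpha\text{ active}}\mu_\alpha y_\alpha^1=\langle\sigma,y-u_\cT\rangle .
\]
In $-\langle\sigma,e\rangle=\langle\sigma,y-u'\rangle-\langle\sigma,y-u_\cT\rangle$, the last term thus compensates for the $c_S$ on loaded cells. All other parts of $\sigma$ are locally bounded by $\eta(\omega_T)$, and \eqref{eq:y} gives $-\langle\sigma,e\rangle\lesssim\eta(\cR)(\eta(\cR)+\norm e)$. Since $E(u_\cT)-E(u')=-\langle\sigma,e\rangle-\frac12a(e,e)$, Young's inequality completes the proof.
\end{proof}

\subsection{Refining the triangulations}
For cellwise polynomials $q,\tilde q$ as above, let
\[
 Z(\cT;q,\tilde q)^2=\sum_{\text{cells }S}\bigl(Z_S(q)^2+\tilde Z_S(\tilde q)^2\bigr).
\]
The next lemma is our counterpart of \cite[Lem.~2.4, 3.4]{BEEV}. It reduces $Z$ by a prescribed factor, at the cost of refining towards a set of dimension $k-1$. Set $\beta=\frac32$ in case (O) and $\beta=1$ in case (S), so that $s^*=\beta/(k-1)$.

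\begin{lemma}\label{lem:tail}
There exists $C_1$ such that for all $\cT,q,\tilde q$ and all integers $J\ge1$, there is a mesh $\cT^+\ge\cT$ with
\[
 \#\cT^+\le C_1J2^{(k-1)J}\#\cT,\qquad Z(\cT';q,\tilde q)\le C_12^{-\beta J}Z(\cT;q,\tilde q)\quad\text{for all }\cT'\ge\cT^+ .
\]
\end{lemma}

\begin{proof}
Fix $T\in\cT$ with a cell $S$, and write $h=h_T$. Call a descendant of $T$, or $T$ itself, \emph{critical} if it has a cell $S'\subseteq S$ such that $S'$ meets $\partial S$ or $Y_{S'}(q)+Y_{S'}(\tilde q)>0$. By \eqref{eq:Ymono}, parents of critical descendants are critical.

We claim that the generation of size $h'$ contains $O((h/h')^{k-1})$ critical simplices. For the cells meeting $\partial S$, this is clear. Suppose that $Y_{S'}(q)>0$, and choose $i,j$ such that $\partial_jq^i$ attains $U=U_{S'}(q)>0$. Since $L_{S'}(q)<\Lambda h'U$, we have $\abs{q^i}\lesssim h'U$ on $S'$. By equivalence of norms for polynomials, $\abs{\partial_jq^i}\gtrsim U$ on a fixed fraction of $S'$. This fraction lies in
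\[
 \Omega_{ij}=\{x\in S\colon\abs{q^i(x)}<Ch'\abs{\partial_jq^i(x)}\}.
\]
On a line in direction $j$ on which $q^i$ is not constant, $\partial_jq^i/q^i=\sum_l(t-t_l)^{-1}$, where the $t_l$ are the at most $p$ complex zeros. Each point of $\Omega_{ij}$ on this line is therefore within $pCh'$ of a zero. Lines on which $q^i$ is constant do not meet $\Omega_{ij}$. By Fubini's theorem, $\abs{\Omega_{ij}}\lesssim h'h^{k-1}$. The same argument applies to $\tilde q$, and the claim follows.

We now bisect critical simplices recursively, up to $dJ$ generations below $\cT$, and let $\cT^+$ be the conforming closure. The claim and (M2) bound $\#\cT^+$. In any $\cT'\ge\cT^+$, the critical elements inside $T$ have size at most $2^{-J}h$. Their cells have total measure $\lesssim2^{-J}\abs S$, by the claim for $h'=2^{-J}h$. With \eqref{eq:Ymono}, we obtain
\[
 \sum_{S'\subseteq S}Y_{S'}(q)^2\lesssim2^{-3J}Y_S(q)^2,
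\]
and likewise for $\tilde q$. Jumps occur only on the boundaries of the old cells. Their squared norms enter $Z^2$ with the weight $h_{T'}^{2\beta}$ of a critical element $T'$, and thus gain the factor $2^{-2\beta J}$.
\end{proof}

\subsection{Solving the discrete problems}\label{sec:cost}

\begin{lemma}\label{lem:cost}
The functions $\tilde M_\lambda$ in \eqref{eq:dilate} can be chosen such that $\rho(v)$ and $w(v)$ are computed in $O(\sum_\lambda(j_\lambda+1)^3)$ operations.
\end{lemma}

\begin{proof}
We maintain the property that $M_\lambda$ and $\tilde M_\lambda$ are continuously differentiable, convex and piecewise quadratic, with nonincreasing second derivative. At leaves this holds for $M_\lambda$, whose second derivative takes only the values $\kappa_\lambda$ and $0$. The property is preserved by positive combinations. It is also preserved by the minimization in \eqref{eq:up}, because
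\[
 M_\lambda'\bigl(y+G_\lambda'(y)/\kappa_\lambda\bigr)=G_\lambda'(y),\qquad 1/M_\lambda''=1/G_\lambda''+1/\kappa_\lambda
\]
at corresponding points. The compression below does not decrease the smallest positive second derivative. By induction and \eqref{eq:graph}, the positive values of $M_\lambda''$ thus lie in $[C^{-j_\lambda}\kappa_\lambda,\kappa_\lambda]$.

Write $F=M_\lambda'$ and $\gamma=\gamma_\lambda$. Cut $\R$ at zero, at the first and last breakpoints of $F$, and wherever $F'$ passes from one of the ranges $(\gamma^{-i-1}\kappa_\lambda,\gamma^{-i}\kappa_\lambda]$ to another. This produces $O((j_\lambda+1)^3)$ cuts. Let $\hat F$ interpolate $F$ linearly between the cuts and equal $F$ outside. On an interval $[t_1,t_2]$ between consecutive cuts, the slopes of $F$ and $\hat F$ differ by at most the factor $\gamma$. If $0\le t_1\le t\le t_2$, comparison at the point $\min\{t_1+\gamma(t-t_1),t_2\}\le\gamma t$ gives $F(t)\le\hat F(\gamma t)$ and $\hat F(t)\le F(\gamma t)$. Thus
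\[
 F(t)\le\hat F(\gamma t)\le F(\gamma^2t)\quad\text{for }t\ge0,
\]
and the reverse inequalities hold for $t\le0$. Hence $\tilde M_\lambda(t)=M_\lambda(0)+\int_0^t\hat F(\gamma t')\,dt'$ satisfies \eqref{eq:dilate} and has the required form.

At each $\lambda$, both passes merge or scan boundedly many sorted lists of length $O((j_\lambda+1)^3)$. Building the graph from the bisection trees and assembling the residual take $O(\#\cT)$ operations.
\end{proof}

\begin{algo}[Adaptive method]\label{alg}
Choose $\theta\in(0,1]$, $\vartheta>0$ and a tolerance $\varepsilon>0$. Starting from $\cT_0$ and $v_0=u_0$, repeat for $n=0,1,\dots$:
\begin{enumerate}[{\bf(i)}]
\item Compute $\rho_n=\rho(v_n)$ and $w(v_n)$ on $\cT_n$ by \eqref{eq:rho}, and $\eta_n=\eta(\cT_n,v_n)$ by \eqref{eq:eta}. If $\zeta_n=\rho_n+\eta_n\le\varepsilon$, return $v_n$.
\item If $\rho_n>\vartheta\eta_n$, set $v_{n+1}=v_n+w(v_n)$ and $\cM_n=\emptyset$.
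\item Otherwise, set $v_{n+1}=v_n$ and choose $\cM_n\subseteq\cT_n$ with $\eta(\cM_n,v_n)^2\ge\theta\eta_n^2$, of at most twice the minimal cardinality.
\item Obtain $\cT_{n+1}$ from $\cT_n$ and $\cM_n$ as in (M2).
\end{enumerate}
\end{algo}

The selection in (iii) can be carried out at linear cost by binning \cite{S07}.

\section{Convergence analysis}\label{sec:conv}

We first show that C\'ea's lemma and efficiency of $\eta$ hold up to a term to which Lemma~\ref{lem:tail} applies. For a mesh $\cT$ with Scott--Zhang projector $I$, let
\[
 q_\cT=\nabla_\Sigma(Iu)^1,\qquad\tilde q_\cT|_S=\Pi\sigma_S^1(Iu),\qquad Z(\cT)=Z(\cT;q_\cT,\tilde q_\cT).
\]

\begin{lemma}\label{lem:cea}
For every mesh $\cT$, we have $\norm{u-u_\cT}+\eta(\cT,u_\cT)\lesssim\err(\cT)+Z(\cT)$.
\end{lemma}

\begin{proof}
Write $v=Iu$, $\sigma_S=\sigma_S(v)$ and $\tilde q=\tilde q_\cT$. Let
\[
 \epsilon_T=\norm{u-v}_T+\osc_T+\sum_{\text{cells }S\subseteq T}\bigl(Z_S(q_\cT)+\tilde Z_S(\tilde q)\bigr),
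\]
and let $\bar\epsilon_T$ be the sum of these quantities over $\omega_T$. Then $\epsilon^2=\sum_T\epsilon_T^2\lesssim\err(\cT)^2+Z(\cT)^2$.

\emph{Step 1: unconstrained residuals in case (S).} The functional $\sigma(u)$ vanishes on all $w\in V_0$ with $w^1=0$ on $\Sigma$. The standard bubble function estimates \cite{Ver} therefore give $\abs{\sigma_T}_T\lesssim\epsilon_T$. They also give $\abs{\sigma_S^i}_S\lesssim\bar\epsilon_T$ for facets $S\subset T$, unless $S$ is a cell and $i=1$.

\emph{Step 2: complementarity on cells.} Let $S\subseteq T$ be a cell, and let $b$ be the product of the barycentric coordinates on $T$ that belong to the vertices of $S$, extended by zero. For $w\in H^1(T)$, using Step 1 in case (S),
\begin{equation}\label{eq:bubble}
 \Bigl|\langle\sigma(u),bw\be_1\rangle-\int_S\tilde q\,b\,w\Bigr|\lesssim\epsilon_T\norm w_T .
\end{equation}
Call $S$ a \emph{contact cell} if $\abs{\tilde q}_S>C_0\epsilon_T$, with a sufficiently large constant $C_0$. On such a cell, $\tilde q$ or $-\tilde q$ lies in $P_S$ by Lemma~\ref{lem:star}(a). Since $\langle\sigma(u),b\be_1\rangle\ge0$, taking $w=1$ in \eqref{eq:bubble} shows that $\tilde q\in P_S$.

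Next take $w=u^1-v^1+\sum_{x_\alpha\in S}v^1_\alpha\varphi_\alpha$. Then $w=u^1$ on $S$, and $\norm w_T\lesssim\epsilon_T+\abs{v^1}_{S,*}$. Both functions $u\pm bw\be_1$ lie in $\cK$, so that $\langle\sigma(u),bw\be_1\rangle=0$. We have $u^1\ge\abs{v^1}-\abs{u^1-v^1}$ on $S$, and equivalence of norms for the polynomial $v^1$ gives
\[
 \abs{\tilde q}_S\bigl(c\abs{v^1}_{S,*}-C\epsilon_T\bigr)\le\int_S\tilde q\,b\,u^1\lesssim\epsilon_T\bigl(\epsilon_T+\abs{v^1}_{S,*}\bigr).
\]
For large $C_0$, we conclude that
\begin{equation}\label{eq:contact}
 \abs{v^1}_{S,*}\lesssim\epsilon_T\quad\text{on contact cells.}
\end{equation}

\emph{Step 3: the indicators of $v$.} Set $c_S=\tilde q\,\be_1\in C_S$ on contact cells that do not meet $\Gamma_D$, and $c_S=0$ on all other elements and facets. We claim that
\begin{equation}\label{eq:small}
 \abs{\sigma_S-c_S}_S\lesssim\bar\epsilon_T\quad\text{for all }S\subseteq T .
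\end{equation}
For cells that do not meet $\Gamma_D$, this follows from the definitions and Step 1. The other cells meet $\partial\Sigma$, and Lemma~\ref{lem:star}(b) applies to $\tilde q$. It remains to consider a facet $S=T\cap T'$ in case (O).

If both $T$ and $T'$ are contact cells, we use \eqref{eq:contact} and an inverse estimate. Otherwise, Lemma~\ref{lem:star}(b) at the barycenter of $S$ gives $\abs{\sigma_T}_T+\abs{\sigma_{T'}}_{T'}\lesssim\bar\epsilon_T$. By the Lewy--Stampacchia inequality, $\Delta u\in L_2(D)$, and $-\Delta u=f$ almost everywhere on $\{u>0\}$; see \cite[Ch.~5]{Rod}. In particular $u\in H^2_{\rm loc}(D)$, so $\nabla u$ and $\Delta u$ vanish almost everywhere on $\{u=0\}$. Testing with the bubble function of $S$ yields
\[
 \abs{\sigma_S}_S\lesssim\sum_{T''\in\{T,T'\}}\bigl(\norm{u-v}_{T''}+h_{T''}\norm{\Delta(u-v)}_{L_2(T'')}\bigr).
\]
On $T\cap\{u>0\}$, we have $\Delta(u-v)=\sigma_T$. On $T\cap\{u=0\}$, \eqref{eq:var} gives
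\[
 h_T\abs{\Delta(u-v)}=h_T\abs{\Delta v}\lesssim\abs T^{-1/2}Y_T(\nabla v)+\abs{\nabla(u-v)} .
\]
The same holds on $T'$. This proves \eqref{eq:small}, and hence $\eta(\cT,v)\lesssim\epsilon$.

\emph{Step 4: an admissible approximation.} Define $\tilde v$ by replacing $v^1_\alpha$ by zero if $x_\alpha$ lies in a cell with $c_S\ne0$, or if $x_\alpha\in\Sigma$ and $v_\alpha^1<0$. No coefficient on $\Gamma_D$ is changed, so $\tilde v\in\cK(\cT)$. Changes of the first kind are bounded by \eqref{eq:contact}. Those of the second kind are bounded by Lemma~\ref{lem:star}(c), because $\abs{\min\{v^1,0\}}\le\abs{u^1-v^1}$ on $\Sigma$. Thus $\sum_T\norm{u-\tilde v}_T^2\lesssim\epsilon^2$. Moreover, $\int_Sc_S\cdot(\tilde v-u)=-\int_Sc_S\cdot u\le0$. With \eqref{eq:small}, we obtain
\[
 E(\tilde v)-E(u)=\frac12a(\tilde v-u,\tilde v-u)+a(u-v,\tilde v-u)+\sum_S\int_S\sigma_S\cdot(\tilde v-u)\lesssim\epsilon^2 .
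\]
Since $E(u_\cT)\le E(\tilde v)$, \eqref{eq:convex} gives $\norm{u-u_\cT}\lesssim\epsilon$. By Lemma~\ref{lem:stab}, $\eta(\cT,u_\cT)\lesssim\eta(\cT,v)+\norm{v-u_\cT}\lesssim\epsilon$.
\end{proof}

\begin{prop}\label{prop:class}
Let $0<s<s^*$ and $A_s<\infty$. For every $\epsilon>0$ there is a mesh $\cT^*$ with
\[
 \norm{u-u_{\cT^*}}+\eta(\cT^*,u_{\cT^*})\le\epsilon,\qquad\#\cT^*-\#\cT_0\lesssim(A_s/\epsilon)^{1/s}.
\]
\end{prop}

\begin{proof}
Since $\beta/s>k-1$, we can fix $J$ such that $\tau=2C_12^{-\beta J}<1$ and $C_1J2^{(k-1)J}\le\frac12\tau^{-1/s}$. By the definition of $A_s$, there are meshes $\hat\cT_n$ with $\#\hat\cT_n\lesssim\tau^{-n/s}$ and $\err(\hat\cT_n)\lesssim\tau^nA_s$. Starting from $\cT_0^*=\cT_0$, let
\[
 \cT^*_{n+1}=(\cT_n^*)^+\vee\hat\cT_{n+1},
\]
where $(\cT_n^*)^+$ is given by Lemma~\ref{lem:tail} for $q_{\cT_n^*}$ and $\tilde q_{\cT_n^*}$. Then $\err(\cT_n^*)\lesssim\tau^nA_s$. Moreover, $\#\cT^*_{n+1}\le\frac12\tau^{-1/s}\#\cT_n^*+\#\hat\cT_{n+1}$, which implies $\#\cT_n^*\lesssim\tau^{-n/s}$.

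The interpolants of $u$ on $\cT_n^*$ and $\cT_{n+1}^*$ differ by $O(\err(\cT_n^*))$ in $V$. The projections of the data differ by the same order in the weighted norms $\abs\cdot_S$, summed in squares. Lipschitz continuity of $Y_S$ and $X_S$ and inverse estimates therefore give
\[
 Z(\cT^*_{n+1})\le Z(\cT^*_{n+1};q_{\cT_n^*},\tilde q_{\cT_n^*})+C\err(\cT_n^*)\le\frac\tau2Z(\cT_n^*)+C'\tau^nA_s .
\]
Since $Z(\cT_0)\lesssim\norm u+\norm f_{L_2}+\norm{f_N}_{L_2}\lesssim A_s$, it follows that $Z(\cT_n^*)\lesssim\tau^nA_s$. By Lemma~\ref{lem:cea}, error and estimator on $\cT_n^*$ sum to at most $C''\tau^nA_s$. We take the first $n\ge0$ for which this bound is at most $\epsilon$.
\end{proof}

We can now state the main result.

\begin{theorem}\label{thm:main}
Consider problem {\rm(O)} or {\rm(S)} with $d\ge2$ and $p\ge1$. Let $\kappa$ satisfy \eqref{eq:kappa} and let $\Lambda\ge\Lambda_0$.
\begin{enumerate}[{\rm(i)}]
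\item For all $\theta\in(0,1]$ and $\vartheta>0$, there exists $\delta<1$ such that the iterates of Algorithm~\ref{alg} satisfy
\[
 \norm{u-v_n}^2\lesssim E(v_n)-E(u)\lesssim\zeta_n^2,\qquad\zeta_{n+i}\lesssim\delta^i\zeta_n\quad\text{for }n,i\ge0 .
\]
\item There exist $\theta^*,\vartheta^*>0$, independent of the data and of $s$, such that the following holds for $\theta\le\theta^*$ and $\vartheta\le\vartheta^*$. If $0<s<s^*$, with $s^*$ as in \eqref{eq:sstar}, and $\varepsilon\le A_s<\infty$, then the algorithm returns $v_N\in\cK$ with $\norm{u-v_N}\lesssim\varepsilon$. Both $\#\cT_N$ and the total number of operations are bounded by a fixed multiple of $(A_s/\varepsilon)^{1/s}$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:frame} and \eqref{eq:convex},
\begin{equation}\label{eq:alg}
 \norm{v_n-u_{\cT_n}}+\norm{w(v_n)}\lesssim\rho_n .
\end{equation}
With Proposition~\ref{prop:drel} and Lemma~\ref{lem:stab}, we obtain $\rho_n^2\le E(v_n)-E(u)\lesssim\zeta_n^2$. For fixed $c>0$, the quantity $H_n=E(v_n)-E(u)+c\eta_n^2$ is thus equivalent to $\zeta_n^2$.

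In a correction step, the energy decreases by at least $\rho_n^2$, and $\eta_{n+1}\le(\vartheta^{-1}+C)\rho_n$. For sufficiently small $c$, this gives $H_n-H_{n+1}\ge\rho_n^2/2\gtrsim H_n$. In a refinement step, the energy is unchanged, and Lemma~\ref{lem:stab} gives $H_n-H_{n+1}\ge c\theta(1-2^{-1/d})\eta_n^2\gtrsim H_n$. This proves (i).

For (ii), consider a refinement step. Take $\cT^*$ from Proposition~\ref{prop:class} with $\epsilon=\vartheta\eta_n$, and put $\cT'=\cT_n\vee\cT^*$. Lemma~\ref{lem:stab}, Proposition~\ref{prop:drel} and \eqref{eq:convex} yield
\[
 \eta(\cT',u_{\cT'})\lesssim\eta(\cT^*,u_{\cT^*})+\norm{u_{\cT'}-u_{\cT^*}}\lesssim\vartheta\eta_n .
\]
Let $\cR$ be the set from Proposition~\ref{prop:drel} for $\cT'\ge\cT_n$. The same results, with \eqref{eq:alg} and $\rho_n\le\vartheta\eta_n$, give $\norm{v_n-u_{\cT'}}\lesssim\eta(\cR,v_n)+\vartheta\eta_n$. Since $\cT_n\setminus\cR\subseteq\cT'$,
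\[
 \eta_n\le\eta(\cR,v_n)+\eta(\cT',u_{\cT'})+C\norm{v_n-u_{\cT'}}\le C_2\bigl(\eta(\cR,v_n)+\vartheta\eta_n\bigr),
\]
where $C_2$ does not depend on $\theta$, $\vartheta$ or $s$. With $\vartheta^*=1/(2C_2)$ and $\theta^*=1/(2C_2)^2$, the set $\cR$ satisfies the marking criterion. Therefore, by (M1),
\[
 \#\cM_n\le2\#\cR\lesssim\#\cT'-\#\cT_n\le\#\cT^*-\#\cT_0\lesssim(A_s/\zeta_n)^{1/s}.
\]

By (i), the algorithm stops at some index $N$, and we may assume $N\ge1$. For $n<N$ we have $\varepsilon<\zeta_{N-1}\lesssim\delta^{N-n}\zeta_n$. In particular, $\varepsilon\lesssim\delta^N\zeta_0\lesssim\delta^NA_s$. With (M2), it follows that
\begin{equation}\label{eq:card}
 \#\cT_n\lesssim\delta^{(N-n)/s}(A_s/\varepsilon)^{1/s},\qquad0\le n\le N .
\end{equation}

It remains to estimate the sum in Lemma~\ref{lem:cost} for the frame of $\cT_n$. By (M3), all heights are at most $n_0n+1$. Let $0\le i\le n$ and $j_\lambda>n_0i$. Then $\psi_\lambda$ is a hat function whose support contains a simplex of generation at least $\abs\lambda+n_0i$ from the bisection trees of $\cT_n$. The ancestor of generation $\abs\lambda$ of this simplex has $x_\lambda$ as a vertex, and by (M3) it belongs to the bisection trees of $\cT_{n-i}$. Ancestor and vertex determine $\lambda$, so $\#\{\lambda\colon j_\lambda>n_0i\}\lesssim\#\cT_{n-i}$. Consequently,
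\[
 \sum_\lambda(j_\lambda+1)^3\lesssim\sum_{i=0}^n(i+1)^3\,\#\cT_{n-i}\lesssim\delta^{(N-n)/s}(A_s/\varepsilon)^{1/s}.
\]
All other parts of a step have costs linear in the size of the meshes involved. Summation over $n\le N$, using \eqref{eq:card}, completes the proof.
\end{proof}

For the obstacle problem, the threshold $s^*$ coincides with the limit imposed by a typical free boundary.

\begin{prop}\label{prop:sharp}
In case {\rm(O)}, let an open subset of $D$ be divided by a connected, nonplanar $C^2$ hypersurface $\Gamma$. Suppose that $u=0$ on one side, and that on the other side $u$ is $C^2$ up to $\Gamma$, with $u=0$, $\nabla u=0$ and $\Delta u\ne0$ on $\Gamma$. Then for each $p$ there exists $c>0$, depending on $u$, such that $\min_{v\in V(\cT)}\norm{u-v}\ge c\,(\#\cT)^{-s^*}$ for all meshes $\cT$.
\end{prop}

\begin{proof}
Constants in this proof may depend on $u$. After an overlay with a fixed uniform mesh, we may assume that all elements are small. Bisection produces only finitely many facet normals, so there is a relatively compact open piece $\Gamma'\subset\Gamma$ that is uniformly transversal to all facets.

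The patch of each element meeting $\Gamma'$ contains a part of $\Gamma$ of area $\gtrsim h_T^{d-1}$. These elements thus satisfy $\sum h_T^{d-1}\lesssim1$. By transversality, the part of $\Gamma'\cap T$ within distance $th_T$ of $\partial T$ has area $\lesssim th_T^{d-1}$. Fix a small $t>0$, and let $\cR$ consist of the elements that contain a ball of radius $th_T$ centered on $\Gamma'$. Then $\cR$ covers at least half of $\Gamma'$, so $\sum_{T\in\cR}h_T^{d-1}\gtrsim1$.

On such a ball, with center $x_0$ and suitably oriented unit normal $\nu$, we have $\nabla u(x)=\Delta u(x_0)\,(\nu\cdot(x-x_0))_+\,\nu+o(h_T)$, uniformly in $x_0$. The squared $L_2$-distance of this field to $\PP_{p-1}^d$ is $\gtrsim h_T^{d+2}$. Finally, H\"older's inequality gives $\sum_{T\in\cR}h_T^{d+2}\gtrsim(\#\cT)^{-3/(d-1)}$.
\end{proof}

\section{Conclusions and Outlook}\label{sec:concl}

For all rates below $s^*$, the obstacle and Signorini problems considered here can be solved adaptively at the cost suggested by unconstrained best approximation of their solutions and data. The polynomial degree is arbitrary, and no assumption on the contact set, on strict complementarity or on the regularity of the contact force is needed.

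The result has some limits. The endpoint $s=s^*$ is not covered. For Signorini's problem with $d\ge3$, we do not claim that $1/(d-2)$ is the best possible threshold; it is caused by the jump terms in Lemma~\ref{lem:tail}. We have assumed constant coefficients, a flat contact boundary, and Dirichlet data that, after subtraction of the obstacle, are represented in $\cK(\cT_0)$. The constants depend on $p$, and the method has not been tested numerically. Curved contact boundaries and friction are natural next cases.

\end{document}
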